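# Approximation in Lipschitz-free spaces and Lindenstrauss's retraction problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** Every infinite-dimensional Banach space contains a compact set whose little Hölder space fails the approximation property. It also contains a uniformly discrete set whose Lipschitz-free space fails the bounded approximation property. Consequently, some dual Banach space has the approximation property but not the bounded one. The same construction gives a separable Banach space that is not a uniform retract of its bidual.

## 1. Introduction

We write AP, λ-BAP and MAP for the approximation property and its λ-bounded and metric versions. The compact approximation property (CAP) is the weakening of the AP in which compact operators replace finite-rank ones. For a pointed metric space $M$, $\mathcal F(M)$ is the canonical predual of $\mathrm{Lip}_0(M)$. The subspace of uniformly locally flat functions is $\mathrm{lip}_0(M)$.

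García-Lirola and Rueda Zoca [GR] studied duality for these spaces and their vector-valued versions, notably for compact and for uniformly discrete $M$. In [GR, Remark 3.2] and in the duality theorems of [GPR], the AP of $\mathcal F(M)=\mathrm{lip}_0(M)^*$ appears as a hypothesis. We show that this hypothesis can fail. The method also answers three older questions.

### Previous results

**Compact spaces.** $\mathcal F(M)$ has the BAP when $M$ is doubling [LP], and the MAP when $M$ is countable and compact [Dal]. Godefroy and Ozawa [GO] found a compact convex set whose free space fails the AP. Hájek, Lancien and Pernecká [HLP] found a Cantor set with the same property. Both examples lie in a Banach space that itself fails the AP, and their free spaces are not duals.

**Uniformly discrete spaces.** Kalton [K1, Proposition 4.4] proved that $\mathcal F(M)$ has the AP when $M$ is uniformly discrete, and asked whether it has the BAP. Smith [Sm] obtained counterexamples among complete discrete spaces, without uniform discreteness.

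**Dual spaces.** Grothendieck proved that a separable dual with the AP has the MAP. Figiel and Johnson [FJ] showed that the AP does not imply the BAP in general. Whether the AP implies the MAP, or the BAP, for all dual spaces is a classical problem; see [Ca, §3].

**Retractions.** Lindenstrauss [Li] asked in 1964 whether every Banach space is a Lipschitz, or uniform, retract of its bidual. Kalton [K2] gave a nonseparable counterexample and left the separable case open.

### New results

A *gauge* is a continuous, nondecreasing, subadditive function $\omega:[0,\infty)\to[0,\infty)$ that vanishes exactly at $0$. Examples are $t^p$ for $0<p\le1$.

**Theorem A.** *Let $X$ be an infinite-dimensional Banach space and $\omega$ a gauge. There is a Cantor set $K\subset X$ such that, for the metric $\omega(\|x-y\|)$, we have $\mathcal F(K)=\mathrm{lip}_0(K)^*$, and both $\mathrm{lip}_0(K)$ and $\mathcal F(K)$ fail the CAP.*

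**Theorem B.** *Let $X$ be an infinite-dimensional Banach space. For every $\lambda$, it contains a countable, bounded, uniformly discrete set whose free space fails the λ-BAP. It also contains a countable uniformly discrete set whose free space fails the BAP.*

**Theorem C.** *There is a separable Banach space $X$ such that no uniformly continuous map $B_{X^{**}}\to X$ is the identity on $B_X$. In particular, $X$ is neither a Lipschitz nor a uniform retract of $X^{**}$.*

**Corollary D.**

1. *For every $\lambda$, some equivalent norm on $\ell_1$ fails the λ-BAP.*
2. *There is a separable Banach space whose dual has the AP and fails the BAP.*
3. *There is a countable uniformly discrete $M$ such that $\mathcal F(M)$ is not isomorphic to a dual space and is not approximable in the sense of [K3].*
4. *There are a compact $K$ with $\mathrm{lip}_0(K)^*=\mathcal F(K)$ and a separable $E$ such that the canonical map $\mathcal F(K)\hat\otimes_\pi E^*\to\mathrm{lip}_0(K,E)^*$ is not injective. Thus the AP hypothesis in [GPR, Theorem 2.4] cannot be dropped.*

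To my knowledge Theorems A–C are new. The area is moving quickly, and weaker forms may have been announced independently. Theorems B and C give more than bare counterexamples. Theorem B holds inside every infinite-dimensional space, including $\ell_2$. Theorem C excludes every modulus of continuity, even on the ball.

### The idea

As in the work of Enflo [En] and Davie [Dav], we compare normalized traces at successive levels. The new point is that **arbitrarily many levels can be crossed at the cost of one**.

We work on a product of discrete cubes with two kinds of short moves. *Swaps* between adjacent levels make it expensive for an operator to forget a level abruptly. *Flips*, controlled by an earlier level, make it expensive to retain a level once the earlier one has been corrupted. An approximating operator must eventually forget, so it must pay for one or the other.

We also use the polynomial designs of Nisan and Wigderson [NW]. To reach Hilbert space we use a version of the $\mathbb Z/2$-homology covers of Arzhantseva, Guentner and Špakula [AGS].

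### Conventions

Scalars are real, and $C$ denotes absolute constants. We view $\mathrm{Lip}_0(M)$ as the Lipschitz functions modulo constants, so $\langle f,\delta_x\rangle=f(x)-f(0)$.

For $\beta=\sum f_i\otimes\mu_i\in\mathrm{Lip}_0(M)\hat\otimes_\pi\mathcal F(M)$ and an operator $T$ on $\mathcal F(M)$, put
$$\beta(T)=\sum_i\langle f_i,T\mu_i\rangle .$$
Then $|\beta(T)|\le\|\beta\|\|T\|$. The functional $T\mapsto\beta(T)$ is continuous for uniform convergence on compact sets.

A pseudometric is *Hilbertian* if it has the form $\|\varphi(x)-\varphi(x')\|$ for a map $\varphi$ into a Hilbert space.

## 2. The main estimate

We construct a product $Z=\prod_{n\ge0}Z_n$ of finite sets. The $n$-th coordinate of $z\in Z$ carries a bit $b_n(z)\in\{0,1\}$. Fix $o\in Z$. We use the following notation.

- $Z^{(k)}$ is the finite set of points that agree with $o$ in all coordinates $>k+1$.
- $z^{(k)}\in Z^{(k)}$ is the point that agrees with $z$ in all coordinates $\le k+1$.
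- $Z_\xi$ is the set of points with bit sequence $\xi$.
- $\ell(x,y)\in[0,\infty]$ is the first index at which the bits of $x$ and $y$ differ.
- A *$k$-standard measure* is the uniform product probability on $Z$, on some $Z_\xi$, or on some $Z^{(m)}$ with $m\ge k$.

Given pseudometrics $D_1\le D_2\le\cdots$ on $Z$, let $\|F\|_{y,k}$ be the least $A$ such that, for all $x,x'\in Z$,
$$|F(x)-F(x')|\le A\,D_l(x,x'),\qquad l=\min\{k,\ell(x,y)+1\}.$$
Such an $F$ is $A$-Lipschitz for $D_k$. This is all that Theorems A and B use. The bits matter only for Theorem C.

**Proposition 1.** *There are such a space $Z$, Hilbertian pseudometrics $D_1\le D_2\le\dots\le1$, and kernels $t_n:Z\times Z\to[-1,1]$, $n\ge1$, with the following properties.*

**(P1)** *$D_k$ depends only on the coordinates $\le k+1$, and $D=\sup_kD_k$ is a metric.*

**(P2)** *The kernel $t_n$ depends only on the coordinates $\le n$. For every $n$-standard measure,*
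$$t_n(y,y)=1,\qquad \|t_n(\cdot,y)\|_{y,n}\le C,\qquad \int|t_n(x,y)|\,dy\le2^{-n}.$$
*There is an involution $y\mapsto y^*$ that changes only coordinate $n$, preserves these measures, and satisfies $t_n(x,y^*)=-t_n(x,y)$.*

**(P3)** *Let $1\le j<k$ and $1\le L\le2^{j/8}$. There are homeomorphisms $R_\zeta$ of $Z$, indexed by a finite probability space and preserving all $k$-standard measures, and functions $\Phi_{y,\zeta},\Psi_y$ on $Z$, such that*
$$t_j(\cdot,y)-t_k(\cdot,y)=\mathbb E_\zeta\big(\Phi_{y,\zeta}-\Phi_{R_\zeta^{-1}y,\zeta}\big)+\Psi_y \tag{1}$$
*and*
$$D(y,R_\zeta y)\le C2^{-j/2},\qquad\|\Phi_{y,\zeta}\|_{y,k}\le CL^2,\qquad\|\Psi_y\|_{y,k}\le CL^{-2}.$$
*The functions depend on only finitely many coordinates of $y$.*

The essential feature is that the bounds in (P3) do not depend on $k$.

## 3. Proof of Proposition 1

### 3.1. Blocks

For $n\ge-2$ put $q_n=2^{8^{n+3}}$, so that $q_{n+1}=q_n^8$. For $n\ge0$, let $\mathbb F_n$ be the field with $q_n$ elements. Fix a nontrivial additive character $\chi:\mathbb F_n\to\{\pm1\}$, and put
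$$I_n=\mathbb F_n^2,\qquad r_n=q_{n-2}^2 .$$
On $\mathbb R^{I_n}$ we use the normalized expressions
$$(z,z')=\operatorname{avg}_i z(i)z'(i),\qquad\|z\|_8=\big(\operatorname{avg}_iz(i)^8\big)^{1/8}.$$

For each $N\in\{q_{n-1},q_n\}$, fix a partition of $\mathbb F_n$ into sets of size $N$. A *seed* of size $N$ is a triple $(J,P,Q)$, where $J$ is a cell of this partition and $P,Q$ are polynomials over $\mathbb F_n$ of degree $<8$. Let $A_n$ and $A'_n$ be the sets of seeds of sizes $q_n$ and $q_{n-1}$, respectively.

A *tag* is a polynomial $\theta$ over $\mathbb F_n$ of degree $<r_n$. Each tag will be used with only one size. A seed and a tag define a *block* of level $n$, namely the functional
$$u(z)=N^{-1/2}\sum_{t\in J}\chi(Q(t))\,z(t,p(t)),\qquad p=P+t^8Q+t^{16}\theta .$$
Its coefficient vector has Euclidean norm $1$.

**Lemma 2.** *Blocks of level $n$ with different (seed, tag) pairs have supports meeting in at most $2r_n$ points. For a fixed tag and a uniformly random seed of a given size,*
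$$\mathbb E\,u(z)u(z')=(z,z'),\qquad\big(\mathbb E\,u(z)^8\big)^{1/8}\le2\|z\|_8. \tag{2}$$

*Proof.* If the two polynomials $p$ differ, they agree in at most $r_n+15\le 2r_n$ points. Otherwise $P,Q,\theta$ coincide, and the two cells $J$ are disjoint.

Given $J$, the pairs $(\chi(Q(t)),p(t))$, $t\in J$, are uniform and 8-wise independent, by polynomial interpolation. So moments of order at most $8$ can be computed as if these pairs were independent. Averaging over $J$ gives the first identity. In the independent model, Khintchine's inequality and convexity give
$$\mathbb E\,u(z)^8\le105\,\mathbb E\Big(\frac1N\sum_{t\in J}z(t,p(t))^2\Big)^4\le105\|z\|_8^8.\qquad∎$$

### 3.2. Moves

Put $\Omega_n=\{0,1\}\times\{\pm1\}^{I_n}$ and $V=\prod_{n\ge0}\Omega_n$. Write $x_n=(b_n(x),\bar x_n)$ for the *level $n$* of $x\in V$. A block of level $n$ acts on $x$ through $\bar x_n$. Set
$$\sigma_n(x,y)=\|\bar x_n-\bar y_n\|_8\in[0,2].$$

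At each level $n\ge1$, assign distinct tags to the elements of
$$A'_{n+1}\sqcup A_{n-1}\sqcup\Omega_{n-2},$$
omitting the last two sets when $n=1$. This is possible because $q_n^{136}+q_n^2+2^{r_n+1}\le q_n^{r_n}$.

For $n\ge1$ there are two kinds of *moves of step $n$*.

**Swaps.** Let $(\alpha,\alpha')\in A_n\times A'_{n+1}$. Let $u$ be the block of level $n$ with seed $\alpha$ and the tag of $\alpha'$. Let $v$ be the block of level $n+1$ with seed $\alpha'$ and the tag of $\alpha$, multiplied by a sign chosen below.

Both $u$ and $v$ are $q_n^{-1/2}$ times a sum of $q_n$ signed coordinates. The swap exchanges these two lists of signed coordinates, in a fixed order. It preserves $u+v$ and negates $u-v$.

Let $m\ge q_{n+1}^{16}$ be the number of swaps of step $n$. If the signs are chosen independently at random, the squared Hilbert–Schmidt norm of $m^{-1}\sum u\otimes v$ has mean $1/m$. Fix signs for which it is at most $1/m$. Then, averaging over the swaps,
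$$|\mathbb E\,u(z)v(z')|\le4q_nq_{n+1}^{-7}\le2^{-n}\qquad\text{if }\|z\|_\infty,\|z'\|_\infty\le2. \tag{3}$$

**Flips.** Let $\alpha\in A_{n+1}$. For $c\in\Omega_{n-1}$, let $w_{\alpha,c}$ be the block of level $n+1$ with seed $\alpha$ and the tag of $c$. The flip indexed by $\alpha$ negates the entries of $\bar x_{n+1}$ on the support of $w_{\alpha,x_{n-1}}$.

Every move is an involution of $V$ that preserves all bits. A move of step $n$ reads only the *window* $W_n=\{n-1,n,n+1\}$, and changes at most the levels $n$ and $n+1$. Every block used above belongs to exactly one move.

At a given point, a move $\gamma$ changes level $m$ only within the support of one block, which we call *active*. Hence
$$\sigma_m(x,\gamma x)\le2q_m^{-1/8}\le2^{-m-1}. \tag{4}$$
By Lemma 2, every non-active block $u$ of level $m$ satisfies
$$|u(x)-u(\gamma x)|\le4r_mq_{m-1}^{-1/2}=4q_{m-2}^{-2}\le2^{-m-1}. \tag{5}$$
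For $m\in W_n$, both bounds are at most $2^{-n}$.

### 3.3. Kernels

Define functions of $(x,y)\in V\times V$ by
$$\tau_n=(\bar x_n,\bar y_n),\qquad\kappa_n=e^{-\sigma_n}\mathbf 1_{\{b_n(x)=b_n(y)\}},$$
and, for $n\ge1$,
$$a_n=\prod_{m=0}^{n-2}\kappa_m,\qquad t_n=a_n\tau_n,\qquad s_n=1-\kappa_{n-1}\kappa_n\kappa_{n+1}.$$
Then
$$t_n-t_{n+1}=a_n\big[(\tau_n-\tau_{n+1})+(1-\kappa_{n-1})\tau_{n+1}\big]. \tag{6}$$
Since $a_ns_n=a_n-a_{n+3}$, we have
$$\sum_{n\ge1}a_ns_n\le3. \tag{7}$$
This is the source of the uniformity in $k$. For $m\in W_n$ we also have $\sigma_m\le3(1-\kappa_m)\le3s_n$.

Suppose that $x,x'$ have the same bits at levels $\le n-2$, and that $\sum_{m\le n-2}\sigma_m(x,x')\le\eta\le1$. Then
$$|a_n(x,y)-a_n(x',y)|\le2\eta\,a_n(x,y). \tag{8}$$
By symmetry, the same estimate holds in the second variable.

Write $[a]_r=\max\{-r,\min\{a,r\}\}$, so that $|[a]_r-[a']_{r'}|\le|a-a'|+|r-r'|$. Fix $L\ge1$. For a swap $\gamma$ of step $n$ with blocks $u,v$, put
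$$g_\gamma(x,y)=\big[(u+v)(x)-(u+v)(y)\big]_{Ls_n(x,y)}\ \big[(u-v)(y)\big]_L .$$
For a flip $\gamma$ of step $n$ indexed by $\alpha$, put
$$g_\gamma(x,y)=(1-\kappa_{n-1}(x,y))\,[w(x)]_L\,[w(y)]_L,\qquad w=w_{\alpha,y_{n-1}} .$$
These functions depend only on the levels in $W_n$.

**Lemma 3.** *Let $\gamma$ be a move of step $n$ and $\gamma'$ any move. Then:*

(a) $|g_\gamma|\le L^2s_n$;

(b) $|g_\gamma(\gamma'x,y)-g_\gamma(x,y)|\le5L^22^{-n}$;

(c) $|g_\gamma(x,\gamma y)+g_\gamma(x,y)|\le3L^22^{-n}$;

(d) *averaging over the swaps and over the flips of step $n$,*
$$\big|\mathbb E_{\rm swap}\,g_\gamma+\mathbb E_{\rm flip}\,g_\gamma-(\tau_n-\kappa_{n-1}\tau_{n+1})\big|\le C(L^{-6}s_n+2^{-n}).$$

*Proof.* Part (a) is immediate. By (4), a move in either variable changes each $\kappa_m$, $m\in W_n$, by at most $2^{-n}$. It therefore changes $s_n$ by at most $3\cdot2^{-n}$.

(b) Suppose $\gamma$ is a swap. If $\gamma'=\gamma$, then $u+v$ is unchanged. Otherwise neither $u$ nor $v$ is active, and $u+v$ changes by at most $2\cdot2^{-n}$ by (5). The bound follows in both cases.

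Suppose $\gamma$ is a flip. If $w$ is not active for $\gamma'$ at $x$, use (4) and (5). If $w$ is active, then $\gamma'=\gamma$ and $x_{n-1}=y_{n-1}$. In that case $\kappa_{n-1}(x,y)=\kappa_{n-1}(\gamma'x,y)=1$, so both values of $g_\gamma$ vanish.

(c) A swap preserves $(u+v)(y)$ and negates $(u-v)(y)$. Only the change of the truncation level $Ls_n$ contributes. A flip preserves $y_{n-1}$ and negates $w(y)$, so the sum is zero.

(d) Let $U=(u+v)(x)-(u+v)(y)$ and $Y=(u-v)(y)$. Formula (2) applies to $u$ conditionally on $\alpha'$, and to $v$ conditionally on $\alpha$. Together with (3), it gives
$$\mathbb E\,UY=(\tau_n-1)-(\tau_{n+1}-1)+O(2^{-n}).$$
It also gives $\|U\|_{L_8}\le12s_n$ and $\|Y\|_{L_8}\le4$. If $s_n=0$, then $U=0$ and there is no truncation error. Otherwise, with $B=\max\{|U|/s_n,|Y|\}$,
$$\mathbb E\big|UY-[U]_{Ls_n}[Y]_L\big|\le s_n\,\mathbb E\,B^2\mathbf 1_{\{B>L\}}\le s_nL^{-6}\,\mathbb EB^8\le Cs_nL^{-6}.$$

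For flips, (2) gives $\mathbb E\,w(x)w(y)=\tau_{n+1}$. The same argument shows that truncation changes this mean by at most $CL^{-6}$. Multiply by $1-\kappa_{n-1}\le s_n$ and add the two estimates. ∎

### 3.4. Hilbertian pseudometrics

For $n\ge1$, let $G_n$ be the finite graph on $\prod_{m\in W_n}\Omega_m$ whose edges are the pairs of distinct vertices $\{x|_{W_n},(\gamma x)|_{W_n}\}$, where $x\in V$ and $\gamma$ is any move. Let $E_n$ be its edge set. Put
$$Z_0=\Omega_0,\qquad Z_n=\Omega_n\times2^{E_n}\quad(n\ge1).$$
A point $z\in Z$ thus consists of $x\in V$ and sets of edges $S_n\subset E_n$. We regard functions on $V$ as functions on $Z$.

Let $\partial S$ denote the set of vertices of odd degree in $S$. Define
$$\iota_n(z)=\{x|_{W_n}\}\,\triangle\,\partial S_n,\qquad
\rho_n(z,z')=2^{-n}|S_n\triangle S'_n|+\mathbf 1_{\{\iota_n(z)\ne\iota_n(z')\}} .$$
Each $\rho_n$ is a pseudometric and is the square of a Hilbertian pseudometric. Put
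$$\rho_{\le k}=\rho_1+\dots+\rho_k,\qquad D_k=(1-e^{-\rho_{\le k}})^{1/2}.$$
The Gaussian kernel on a Hilbert space is positive definite, so $D_k$ is Hilbertian. Moreover,
$$\tfrac12\min\{1,\rho_{\le k}\}\le D_k^2\le\min\{1,\rho_{\le k}\}. \tag{9}$$
If $\rho_n(z,z')=0$, then $S_n=S'_n$ and $x|_{W_n}=x'|_{W_n}$. Property (P1) follows.

Suppose $\rho_n(z,z')<1$. Then $\partial(S_n\triangle S'_n)=\{x|_{W_n}\}\triangle\{x'|_{W_n}\}$. Each component of a finite graph has an even number of odd vertices. So these two vertices are joined in $G_n$ by a path of at most $2^n\rho_n(z,z')$ edges. We obtain the following.

> **(∗)** If $\rho_n(z,z')<1$, then $z,z'$ have the same bits in $W_n$. If a function of the levels in $W_n$ changes by at most $B2^{-n}$ under every move, then its values at $z$ and $z'$ differ by at most $B\rho_n(z,z')$.

Lift a move $\gamma$ of step $n$ to $Z$ as follows. Replace $x$ by $\gamma x$. For every $l$ such that $x|_{W_l}$ changes, toggle the membership of the edge $\{x|_{W_l},(\gamma x)|_{W_l}\}$ in $S_l$.

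The lift $\tilde\gamma$ is an involution that preserves all bits and all $\iota_l$. It reads finitely many coordinates and changes only those in $[n-1,n+2]$. Thus it preserves every $k$-standard measure with $k>n$, and
$$\sum_l\rho_l(z,\tilde\gamma z)\le2^{2-n}. \tag{10}$$

From now on $x,x',y$ denote points of $Z$.

### 3.5. Verification of (P2) and (P3)

Let $y^*$ be obtained by negating $\bar y_n$. Since $a_n$ does not involve level $n$, this negates $t_n(x,y)$. Under an $n$-standard measure,
$$\int|t_n|\,dy\le\Big(\int\tau_n^2\,dy\Big)^{1/2}=q_n^{-1}.$$
This proves (P2) apart from its Lipschitz bound, which is (11) below.

Fix $j,k,L$ as in (P3). The random index $\zeta$ consists of the following uniform choices:

- a type, swap or flip;
- a residue class modulo $3$;
- for each $n\in[j,k)$ in that class, a move $\gamma_n$ of step $n$ and of that type.

The windows of the chosen moves are disjoint, so these moves commute on $V$. Let $R_\zeta$ be the composition of their lifts, in increasing order of $n$. Both $R_\zeta$ and $R_\zeta^{-1}$ induce the involution $\prod\gamma_n$ on $V$. The map $R_\zeta$ preserves the $k$-standard measures. By (9) and (10), $D(y,R_\zeta y)\le C2^{-j/2}$.

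Summing over the chosen $n$, define
$$\Phi_{y,\zeta}(x)=3\sum_na_n(x,y)\,g_{\gamma_n}(x,y),$$
and define $\Psi_y$ by (1). By (7) and Lemma 3(a), $|\Phi_{y,\zeta}|\le9L^2$.

**Lipschitz bounds.** Let $l=\min\{k,\ell(x,y)+1\}$ and $\eta=\rho_{\le l}(x,x')$. We claim that
$$|t_n(x,y)-t_n(x',y)|\le C\min\{1,\eta\}\qquad(n\le k), \tag{11}$$
$$|\Phi_{y,\zeta}(x)-\Phi_{y,\zeta}(x')|\le CL^2\min\{1,\eta\}. \tag{12}$$
For $\eta\ge1$ these follow from the uniform bounds. So let $\eta<1$.

By (∗), $x$ and $x'$ have the same bits up to level $l+1$. If $l<n\le k$, then $\ell(x',y)=\ell(x,y)\le n-2$, so $a_n(x,y)=a_n(x',y)=0$. Hence only indices $n\le l$ contribute.

For such $n$, (4) and (∗) give
$$\sum_{m\le n-2}\sigma_m(x,x')\le\sum_{m\le n-2}\rho_{m+1}(x,x')\le\eta,\qquad\sigma_n(x,x')\le\eta .$$
Now (11) follows from (8) and from $|\tau_n(x,y)-\tau_n(x',y)|\le\sigma_n(x,x')$. By (8), (∗) and Lemma 3(a),(b), the left side of (12) is at most
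$$3\sum_n2\eta\,a_n(x,y)L^2s_n(x,y)+3\sum_{n\le l}5L^2\rho_n(x,x')\le CL^2\eta .$$
This proves the claim. By (9), we get $\|t_n(\cdot,y)\|_{y,n}\le C$ and $\|\Phi_{y,\zeta}\|_{y,k}\le CL^2$.

**The remainder.** Put $y'=R_\zeta^{-1}y$. It has the same bits as $y$, and $\sum_m\sigma_m(y,y')\le2^{-j}$ by (4). On each chosen window $W_n$ it agrees with $\gamma_ny$. So (7), (8) and Lemma 3(a),(c) give
$$|\Phi_{y,\zeta}+\Phi_{y',\zeta}|\le CL^22^{-j}.$$
Each pair consisting of a type and a step in $[j,k)$ is chosen with probability $1/6$. So (6), (7) and Lemma 3(d) give
$$\big|2\,\mathbb E_\zeta\Phi_{y,\zeta}-(t_j-t_k)(\cdot,y)\big|\le C(L^{-6}+2^{-j}).$$
Since $2^{-j}\le L^{-8}$, it follows that $|\Psi_y|\le CL^{-6}$.

Finally apply (11) and (12) to the other terms of (1), noting that $\ell(x,y')=\ell(x,y)$. We obtain
$$|\Psi_y(x)-\Psi_y(x')|\le C\min\big\{L^{-6},\,L^2\min\{1,\eta\}\big\}\le CL^{-2}\min\{1,\eta\}^{1/2}.$$
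By (9), $\|\Psi_y\|_{y,k}\le CL^{-2}$. Proposition 1 is proved. ∎

## 4. Two lemmas

In each application, $M$ is a metric space with a map to $Z$. We pull functions back from $Z$ to $M$ through this map.

**Lemma 4.** *Let $j,k,L$ be as in (P3). Fix a $k$-standard measure and a continuous map $y\mapsto\nu_y\in\mathcal F(M)$ on its support. Suppose that $\mathrm{Lip}_M(F)\le H\|F\|_{y,k}$ for all $F$ and all $y$ in the support. Then the tensors $\beta_n=\int t_n(\cdot,y)\otimes\nu_y\,dy$ satisfy*
$$\|\beta_j-\beta_k\|_\pi\le CH\Big(L^2\sup_{y,\zeta}\|\nu_y-\nu_{R_\zeta y}\|+L^{-2}\sup_y\|\nu_y\|\Big).$$

*Proof.* By (1) and invariance of the measure,
$$\beta_j-\beta_k=\mathbb E_\zeta\int\Phi_{y,\zeta}\otimes(\nu_y-\nu_{R_\zeta y})\,dy+\int\Psi_y\otimes\nu_y\,dy .$$
Apply the bounds in (P3). ∎

**Lemma 5.** *Let $X$ be an infinite-dimensional Banach space and $(H_i)$ a sequence of finite-dimensional Hilbert spaces. There are linear contractions $J_i:H_i\to X$ such that, whenever $\sum\|h_i\|<\infty$ and $x=\sum J_ih_i$,*
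$$\Big\|\sum_{i\le m}J_ih_i\Big\|\le2\|x\|\quad\text{and}\quad\|h_m\|\le8\|x\|\qquad\text{for all }m.$$

*Proof.* After choosing $J_1,\dots,J_m$, choose finitely many norm-one functionals that 2-norm the sum of their ranges. By Dvoretzky's theorem, choose $J_{m+1}$ with $\|h\|/2\le\|J_{m+1}h\|\le\|h\|$ and with range in the kernels of all functionals chosen so far. This gives the first inequality. The second follows by subtracting consecutive partial sums. ∎

## 5. Proof of Theorem A

Normalize $\omega(1)=1$. Subadditivity gives $\omega(st)\ge s\,\omega(t)/2$ for $0\le s\le1$. For $i\ge1$, choose $c_i\in(0,1]$ with $\omega(c_i)=2^{-i}$. Then $c_i\le2^{1-i}$. Choose integers $n_i$ such that
$$n_i\ge8i,\qquad n_{i+1}\ge n_i+2,\qquad\omega(2^{-n_i/2})\le2^{-4i}.$$

Let $\varphi_i:Z\to H_i$ realize the pseudometric $c_iD_{n_i}$, with $\varphi_i(o)=0$. By (P1) its range is finite, so we may take $H_i$ finite-dimensional. With $J_i$ from Lemma 5, the map $\varphi=\sum J_i\varphi_i$ is continuous and injective. Identify $Z$ with the Cantor set $K=\varphi(Z)$. The metric $d(x,x')=\omega(\|\varphi(x)-\varphi(x')\|)$ satisfies
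$$\frac{2^{-i}}{16}D_{n_i}\le d\le\omega\Big(\sum_mc_mD_{n_m}\Big)\le1 . \tag{13}$$

**Duality.** Locally constant functions on $K$ belong to $\mathrm{lip}_0(K)$. For fixed $x'$, the functions
$$x\mapsto\omega\Big(\Big\|\sum_{i\le m}J_i\big(\varphi_i(x)-\varphi_i(x')\big)\Big\|\Big)$$
are locally constant and 2-Lipschitz, and they converge to $d(\cdot,x')$. Thus $\mathrm{lip}_0(K)$ separates points uniformly. For a compact space this implies $\mathrm{lip}_0(K)^*=\mathcal F(K)$ [We, Theorem 3.3.3].

**A tensor of trace one.** Using the uniform measure on $Z$, put
$$\beta_n=\int t_n(\cdot,y)\otimes\delta_y\,dy .$$
By (P2), $\beta_n(\mathrm{Id})=\int(t_n(y,y)-t_n(o,y))\,dy=1$.

Apply Lemma 4 with $j=n_i$, $k=n_{i+1}$ and $L=2^i$. By (13) we may take $H=C2^i$, and
$$d(y,R_\zeta y)\le C\omega(2^{-n_i/2})\le C2^{-4i}.$$
Therefore
$$\|\beta_{n_i}-\beta_{n_{i+1}}\|_\pi\le C2^i\big(2^{2i}2^{-4i}+2^{-2i}\big)\le C2^{-i}.$$
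All functions in the proof of Lemma 4 are locally constant, so this estimate holds in $\mathrm{lip}_0(K)\hat\otimes_\pi\mathcal F(K)$. Hence $\beta_{n_i}$ converges there to a tensor $\beta$ with $\beta(\mathrm{Id})=1$.

**It annihilates compact operators.** The involution in (P2), for $n=n_i$, gives
$$\beta_{n_i}=\frac12\int f_{i,y}\otimes\mu_{i,y}\,dy,\qquad f_{i,y}=2^{-i}t_{n_i}(\cdot,y),\quad\mu_{i,y}=2^i(\delta_y-\delta_{y^*}).$$
By (P1), $D_{n_m}(y,y^*)=0$ for $m<i$. Thus $d(y,y^*)\le\sum_{m\ge i}2^{-m}$, and $\|\mu_{i,y}\|\le2$.

Also $\mathrm{Lip}(f_{i,y})\le C$ and $|f_{i,y}|\le2^{-i}$. So $f_{i,y}\to0$ uniformly on each compact subset of $\mathcal F(K)$, uniformly in $y$. Consequently $\beta(T)=0$ for every compact operator $T$, and $\mathcal F(K)$ fails the CAP.

Since $\beta\in\mathrm{lip}_0(K)\hat\otimes_\pi\mathcal F(K)$, the functional $S\mapsto\beta(S^*)$ on operators on $\mathrm{lip}_0(K)$ is also continuous for compact convergence. It vanishes on compact operators and equals $1$ at the identity. So $\mathrm{lip}_0(K)$ fails the CAP. ∎

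## 6. Proof of Theorem B

Fix $j\ge1$, and put $L=2^{j/8}$ and $\varepsilon=1/L$. Let
$$N_j=\{(k,z):k\ge j,\ z\in Z^{(k)}\}, \tag{14}$$
with base point $(j,o)$ and the map $(k,z)\mapsto z$ to $Z$.

Let $\varphi_0:Z\to H_0$ realize $D_j$. For $k\ge j$, choose $\varphi_k:Z^{(k)}\to H_k$ such that
$$\|\varphi_k(z)-\varphi_k(z')\|^2=\varepsilon^2\big(D(z,z')^2+2^{-j}\big)\quad(z\ne z'),\qquad\varepsilon\le\|\varphi_k(z)\|\le2\varepsilon .$$
This is possible because the prescribed metric is Hilbertian, of diameter at most $\sqrt2\,\varepsilon$. Translate a realization to contain $0$, and then add an orthogonal vector of length $\varepsilon$. All these Hilbert spaces can be taken finite-dimensional.

Embed $N_j$ into $X$ by $(k,z)\mapsto J_0\varphi_0(z)+J_k\varphi_k(z)$. By Lemma 5, the distance between distinct points $(k,z)$ and $(k',z')$ is, up to absolute constants,
$$\begin{cases}D_j(z,z')+\varepsilon\big(D(z,z')+2^{-j/2}\big),&k=k',\\ D_j(z,z')+\varepsilon,&k\ne k'.\end{cases}$$
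So $N_j$ is uniformly discrete and has diameter at most $C$.

For $j\le n\le k$, put
$$\beta_{n,k}=\mathbb E_{y\in Z^{(k)}}\ t_n(\cdot,y)\otimes\delta_{(k,y)} .$$
As before, $\beta_{j,j}(\mathrm{Id})=1$.

Let $k>j$. The function $t_j(\cdot,y)=t_j(\cdot,y^{(j)})$ is $C$-Lipschitz on $N_j$. The points $(k,y)$ and $(j,y^{(j)})$ are at distance at most $C\varepsilon$. Hence
$$\|\beta_{j,j}-\beta_{j,k}\|_\pi\le C/L .$$
Lemma 4 applies with $H=C/\varepsilon=CL$. The distance from $(k,y)$ to $(k,R_\zeta y)$ is at most $C2^{-j/2}=CL^{-4}$. Thus
$$\|\beta_{j,k}-\beta_{k,k}\|_\pi\le CL\big(L^2L^{-4}+L^{-2}\big)\le C/L .$$
Combining the two estimates,
$$\|\beta_{j,j}-\beta_{k,k}\|_\pi\le C/L\qquad\text{for all }k>j. \tag{15}$$

Consider a rank-one operator $T\mu=\langle f,\mu\rangle\delta_p$, with $f\in\mathrm{Lip}_0(N_j)$ and $p\in N_j$. By (P2), $|\beta_{k,k}(T)|\le C\|f\|2^{-k}$. Every finite-rank operator is a norm limit of sums of such operators, and the $\beta_{k,k}$ are bounded by (15). So $\beta_{k,k}(T)\to0$ for every finite-rank $T$. By (15),
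$$|\beta_{j,j}(T)|\le C\|T\|/L\qquad\text{for every finite-rank }T.$$
If $\mathcal F(N_j)$ has the λ-BAP, it follows that $\lambda\ge2^{j/8}/C$. This proves the first assertion.

Now rescale each $N_j$ to be 1-separated. Translate the sets so that the distance between any two of them exceeds $1$ and both of their diameters. Their union $M$ is 1-separated.

Each $N_j$ is a 1-Lipschitz retract of $M$: send its complement to its base point. So every $\mathcal F(N_j)$ is isometric to a 1-complemented subspace of $\mathcal F(M)$. Therefore $\mathcal F(M)$ fails the BAP. ∎

## 7. Proof of Theorem C

A single separable space must defeat every modulus of continuity. The bits make this possible. Each sparse bit sequence gives a compact set in the bidual, and we choose the sequence after the modulus is known.

### The space

Divide the set $N_j$ of (14) into finite *pieces*. Two points $(k,z)$ and $(k',z')$ lie in the same piece if $k=k'$ and $z,z'$ have the same bits. Put
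$$h_n(z)=2^{-(b_0(z)+\dots+b_n(z))},$$
$$e\big((k,z),(k',z')\big)=\begin{cases}\sup_{n\ge1}h_n(z)D_n(z,z')&\text{within a piece},\\1&\text{between different pieces}.\end{cases}$$
For $\varepsilon\in\{1,\frac12,\frac13,\dots\}$, let $M_{j,\varepsilon}$ be the set $N_j$ with the metric $\frac12(D_j+\varepsilon e)$. Its diameter is at most $1$. Define the separable Banach space
$$X=\Big(\bigoplus_{j,\varepsilon}\mathcal F(M_{j,\varepsilon})\Big)_{\ell_1}.$$

We need two facts about $M=M_{j,\varepsilon}$.

First, $\mathcal F(M)$ has the AP. Enumerate the pieces, starting with the piece of the base point. Fix the first $m$ pieces pointwise and send all the others to the base point. These retractions have finite range, are $2/\varepsilon$-Lipschitz, and converge pointwise to the identity.

Second, for every $y\in Z$ and $k\ge1$,
$$\mathrm{Lip}_M(F)\le\frac{8}{\varepsilon h_k(y)}\,\|F\|_{y,k}. \tag{16}$$
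Between different pieces this follows from $D_l\le1$. Within the piece of $z$, let $l=\min\{k,\ell(z,y)+1\}$. The bits of $z$ and $y$ agree up to index $l-2$, so $h_l(z)\ge h_k(y)/4$. Thus $D_l\le4e/h_k(y)$ on that piece, which proves (16).

### Choice of parameters

Suppose that $r:B_{X^{**}}\to X$ is uniformly continuous and fixes $B_X$. After composing with the radial retraction, we may assume that its range is $B_X$. Let $\omega$ be its modulus of continuity. Each summand $Y$ of $X$ is 1-complemented, so it admits a retraction $B_{Y^{**}}\to B_Y$ with modulus at most $\omega$.

Let $C_0$ be a sufficiently large absolute constant. Choose $\varepsilon$ with $C_0\,\omega(\varepsilon)\le1/4$. For $i\ge1$, choose first $L_i\ge1$ and then $n_i$, increasing in $i$, so that $L_i\le2^{n_i/8}$ and
$$C_0\,\varepsilon^{-1}2^i\Big(L_i^2\,\omega(C_02^{-n_i/2})+L_i^{-2}\Big)\le2^{-i-2}. \tag{17}$$
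Put $j=n_1$, $M=M_{j,\varepsilon}$ and $Y=\mathcal F(M)$. From now on $r$ denotes the retraction $B_{Y^{**}}\to B_Y$.

Let $\xi$ be the indicator of $\{n_1,n_2,\dots\}$. On $Z_\xi$ the weights $h_n$ are constant, and $h_{n_i}=2^{-i}$.

### A compact set in the bidual

Fix a free ultrafilter $\mathcal U$ on $\mathbb N$. For $y\in Z_\xi$ put
$$\mu_y=w^*\text{-}\lim_{k,\mathcal U}\delta_{(k,y^{(k)})}\in B_{Y^{**}},\qquad\nu_y=r(\mu_y)\in B_Y .$$
For $y,y'\in Z_\xi$, the points $(k,y^{(k)})$ and $(k,y'^{(k)})$ lie in the same piece. By (P1), their $e$-distance is at most $\max\{h_k,\sup_{n\le k}h_nD_n(y,y')\}$. Hence
$$\|\mu_y-\mu_{y'}\|\le\tfrac12\Big(D_j(y,y')+\sup_nh_nD_n(y,y')\Big)\le D(y,y'). \tag{18}$$
Since $h_n\to0$, the first bound shows that $\mu$, and hence $\nu$, is continuous for the product topology of $Z_\xi$.

We also have $\|\mu_y-\delta_{(j,y^{(j)})}\|\le\varepsilon$. Since $r$ fixes $B_Y$,
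$$\|\nu_y-\delta_{(j,y^{(j)})}\|\le\omega(\varepsilon). \tag{19}$$

### The contradiction

Put $\beta_n=\int_{Z_\xi}t_n(\cdot,y)\otimes\nu_y\,dy$. The function $t_j(\cdot,y)$ is $C$-Lipschitz on $M$, because the metric dominates $D_j/2$. By (P2) and (19),
$$|\beta_j(\mathrm{Id})-1|\le C\omega(\varepsilon)\le\tfrac14 .$$
Lemma 4, together with (16), (17) and (18), gives
$$\|\beta_{n_i}-\beta_{n_{i+1}}\|_\pi\le2^{-i-2}.$$
So $\beta_{n_i}$ converges in $Y^*\hat\otimes_\pi Y$ to a tensor $\beta$ with $\beta(\mathrm{Id})\ge1/2$.

For $T\mu=\langle f,\mu\rangle\delta_p$, property (P2) gives $|\beta_n(T)|\le2\|f\|2^{-n}$. Thus $\beta(T)=0$. By linearity and density, $\beta$ annihilates all finite-rank operators. Since $Y$ has the AP, $\beta(\mathrm{Id})=0$. This is a contradiction. ∎

## 8. Proof of Corollary D

Let $N_j$ and $M$ be the metric spaces of Section 6.

**1.** Each $N_j$ is countably infinite, bounded and uniformly discrete. So its nonzero Dirac elements are equivalent to the unit vector basis of $\ell_1$. Now apply the bound $\lambda\ge2^{j/8}/C$ from Section 6.

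**2.** Let $Y=(\bigoplus_j\mathcal F(N_j))_{\ell_2}$. Then $Y^*$ is an $\ell_2$-sum of spaces isomorphic to $\ell_\infty$, so it has the AP. The space $Y$ fails the BAP. The BAP passes from a dual space to its predual [Ca, §3], so $Y^*$ fails it too.

**3.** The separable space $\mathcal F(M)$ has the AP [K1, Proposition 4.4] and fails the BAP. By Grothendieck's theorem, it is not isomorphic to a dual.

Suppose it were approximable. This means that its identity is a pointwise limit of equi-uniformly continuous maps $\psi_n$ with relatively compact ranges. By convexity, these maps are uniformly Lipschitz for distances at least $1$. So they are uniformly Lipschitz on the 1-separated set $\delta(M)$.

The linearizations of $\psi_n\circ\delta-\psi_n(0)$ are then uniformly bounded compact operators converging strongly to the identity. By the AP, each is a norm limit of finite-rank operators. This gives the BAP, a contradiction.

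**4.** Take $K$ and $\beta$ from Section 5, and let $E=\mathcal F(K)$. The difference quotients of a map in $\mathrm{lip}_0(K,E)$ form a relatively compact set. Its linearization is therefore compact, and is annihilated by $\beta$. But $\beta$, viewed in $\mathcal F(K)\hat\otimes_\pi E^*$, is nonzero because $\beta(\mathrm{Id})=1$. ∎

## References

[AGS] G. Arzhantseva, E. Guentner, J. Špakula, *Coarse non-amenability and coarse embeddings*, Geom. Funct. Anal. 22 (2012).

[Ca] P. G. Casazza, *Approximation properties*, Handbook of the Geometry of Banach Spaces, Vol. I, North-Holland, 2001.

[Dal] A. Dalet, *Free spaces over countable compact metric spaces*, Proc. Amer. Math. Soc. 143 (2015).

[Dav] A. M. Davie, *The approximation problem for Banach spaces*, Bull. London Math. Soc. 5 (1973).

[En] P. Enflo, *A counterexample to the approximation problem in Banach spaces*, Acta Math. 130 (1973).

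[FJ] T. Figiel, W. B. Johnson, *The approximation property does not imply the bounded approximation property*, Proc. Amer. Math. Soc. 41 (1973).

[GO] G. Godefroy, N. Ozawa, *Free Banach spaces and the approximation properties*, Proc. Amer. Math. Soc. 142 (2014).

[GPR] L. García-Lirola, C. Petitjean, A. Rueda Zoca, *On the structure of spaces of vector-valued Lipschitz functions*, arXiv:1606.05999.

[GR] L. García-Lirola, A. Rueda Zoca, *Unconditional almost squareness and applications to spaces of Lipschitz functions*, arXiv:1605.04699.

[HLP] P. Hájek, G. Lancien, E. Pernecká, *Approximation and Schur properties for Lipschitz free spaces over compact metric spaces*, arXiv:1507.02701.

[K1] N. J. Kalton, *Spaces of Lipschitz and Hölder functions and their applications*, Collect. Math. 55 (2004).

[K2] N. J. Kalton, *Lipschitz and uniform embeddings into $\ell_\infty$*, Fund. Math. 212 (2011).

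[K3] N. J. Kalton, *The uniform structure of Banach spaces*, Math. Ann. 354 (2012).

[Li] J. Lindenstrauss, *On nonlinear projections in Banach spaces*, Michigan Math. J. 11 (1964).

[LP] G. Lancien, E. Pernecká, *Approximation properties and Schauder decompositions in Lipschitz-free spaces*, J. Funct. Anal. 264 (2013).

[NW] N. Nisan, A. Wigderson, *Hardness vs randomness*, J. Comput. System Sci. 49 (1994).

[Sm] R. J. Smith, *Lipschitz-free spaces and Bossard's reduction argument*, arXiv preprint.

[We] N. Weaver, *Lipschitz Algebras*, World Scientific, 1999.
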